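\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\DV}{\operatorname{Div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\jp}[1]{[\![#1]\!]}
\newcommand{\wt}{\langle t\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\vt}{\vartheta}
\newcommand{\fp}{\mathfrak p}
\newcommand{\br}{\mathbf r}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CR}{\mathcal R}

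\begin{document}
\title{\bf Asymptotic stability of a gas bubble in an unbounded viscous liquid
without spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper treats the free boundary problem for a bubble of viscous, heat
conducting ideal gas in a viscous, heat conducting liquid filling the rest of
$\R^3$, with surface tension. The liquid may be incompressible or compressible.
The nonlinear stability theorems known for a bubble in an unbounded liquid
concern spherically symmetric motions of reduced models. We prove that a
spherical bubble is asymptotically stable for the full equations under small
perturbations of arbitrary shape, if the ambient pressure lies above Blake's
threshold. The solution is global, every particle comes to rest, and the
interface converges to a sphere with a definite centre. The threshold is sharp.

The proof follows a scheme introduced by Shibata for compressible flows in a
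fixed exterior domain. We use Lagrange coordinates and divide the linearized
problem into time shifted equations and compensating equations. To include
surface tension we take the mean curvature as an unknown. The decay needed for
the compensating equations is derived from one resolvent estimate, the energy
identity and the decay in the whole space.
\end{abstract}

{\small Key words and phrases. Gas bubble, two-phase Navier--Stokes--Fourier
equations, surface tension, asymptotic stability, maximal regularity.}

\section{Introduction}\label{sec:1}

C.-C.~Lai and M.~I.~Weinstein \cite{LW1} studied how a gas bubble in an
unbounded liquid returns to rest. They formulated a full liquid/gas model and a
reduced one, and proved asymptotic stability for spherically symmetric motions
of the reduced model. Here we consider the full model and assume no symmetry.

We first write down the equations. The gas occupies a bounded domain
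$\Omega_+(t)\subset\R^3$ and the liquid its exterior $\Omega_-(t)$. Let
$\Gamma_t$ be the interface, $n_t$ its unit normal pointing into the liquid, and
$H_t$ the sum of its principal curvatures, equal to $2$ on the unit sphere.
We write $\jp f$ for the liquid trace minus the gas trace. The density $\rho$,
velocity $u$, temperature $\theta$ and pressure $p$ satisfy
\begin{equation}\label{eq:1.1}\begin{aligned}
\pd_t\rho+\dv(\rho u)=0,\qquad
\rho(\pd_tu+u\cdot\nabla u)-\DV(S(u)-pI)=0&\quad\text{in }\Omega_\pm(t),\\
\rho c(\pd_t\theta+u\cdot\nabla\theta)+1_{\Omega_+(t)}\,p\dv u-\kappa\Delta\theta
=S(u):\nabla u&\quad\text{in }\Omega_\pm(t),\\
\jp u=0,\quad\jp\theta=0,\quad\jp{\kappa\nabla\theta}\cdot n_t=0,\quad
\jp{S(u)-pI}n_t=\sigma H_tn_t&\quad\text{on }\Gamma_t .
\end{aligned}\end{equation}
The interface moves with the fluid, and $(u,\theta,p)\to(0,\theta_\infty,p_\infty)$
at infinity, where $\theta_\infty>0$. Here
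$S(u)=\mu(\nabla u+\nabla u^\top)+(\zeta-\frac23\mu)(\dv u)I$. The coefficients
$\mu,c,\kappa>0$ and $\zeta\ge0$ are constant in each phase, and $\sigma>0$.
The gas obeys $p=\CR\rho\theta$ with a constant $\CR>0$. The liquid is of one of
two types, distinguished by its compressibility $\beta$.
\begin{itemize}
\item[(I)] $\rho=\rho_->0$ is constant, so that $\dv u=0$. We put $\beta=0$.
\item[(C)] $p=P(\rho)$, where $P$ is smooth, $P(\rho_-)=p_\infty$ and
$P'(\rho_-)>0$ for some $\rho_->0$. We put $\beta=1/(\rho_-P'(\rho_-))$.
\end{itemize}
Case (I) is the full model of \cite{LW1}, supplied with the usual continuity of
the velocity and of the heat flux.

We take the radius of a given spherical equilibrium as the unit of length. Thus
$u=0$, $\theta=\theta_\infty$, and the gas fills the unit ball $B$ with density
$\rho_+>0$ and pressure
\[
p_*=\CR\rho_+\theta_\infty=p_\infty+2\sigma .
\]
The ambient pressure $p_\infty$ may be negative. The classical condition of
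Blake \cite{Blake} for the static stability of the bubble is
\begin{equation}\label{blake}
3p_*>2\sigma,\qquad\text{that is,}\qquad p_\infty>-4\sigma/3 .
\end{equation}

The reduced model is the isobaric approximation of Prosperetti \cite{Pros}, in
which the gas pressure is uniform in space. For this model Biro and Vel\'azquez
\cite{BV} proved Lyapunov stability in the radial class, and the following
stronger result is known. We quote it only for comparison.

\begin{thm}[\cite{LW1}]
In the isobaric approximation with an incompressible liquid, the family of
spherical equilibria is exponentially asymptotically stable under small
spherically symmetric perturbations.
\end{thm}

In \cite{LW2} the same authors examined non-spherical perturbations of the reduced
model with an irrotational liquid. Without viscosity the linear shape modes are
undamped, and with viscosity the initial value problem is ill-posed. They
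concluded that one has to allow for vorticity in the liquid, for a nonuniform gas
pressure, or for both. Equations \eqref{eq:1.1} contain both effects. As far as
we know, their stability under non-spherical perturbations has remained open.

To state our result, let $\Gamma=\pd B$, $E=\R^3\setminus\overline B$ and
$\Omega=B\cup E$. Derivatives on $\Omega$ are taken in $B$ and $E$ separately.
Let $Z=y\times\nabla$ be the three generators of rotations, acting on vector
fields as Lie derivatives. Fix a radial $\chi_0\in C_0^\infty(B)$ equal to $1$
for $|y|\le1/2$, and set
\begin{gather*}
\|f\|_{\CH^0}=\sum_{|\alpha|\le2}\bigl(\|Z^\alpha f\|_{L_2(\Omega)}
+\|\chi_0\nabla Z^\alpha f\|_{L_2(B)}\bigr),\qquad
\|f\|_{\CH^1}=\|f\|_{\CH^0}+\|\nabla f\|_{\CH^0},\\
\|f\|_{\CL^1}=\sum_{|\alpha|\le2}\|Z^\alpha f\|_{L_1(E)} .
\end{gather*}
A function given on one phase is extended by zero to the other. We describe the
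initial state by a map $X_0(y)=y+\eta_0(y)$ with $\Omega_+(0)=X_0(B)$, and write
\[
u_0\circ X_0=v_0,\qquad\theta_0\circ X_0=\theta_\infty(1+\vt_0),\qquad
\rho_0\circ X_0=\rho_+(1+s_0)\ \text{ in }B .
\]
In case (C) we also write $p_0\circ X_0=p_\infty+q_0$ in $E$. We always assume
that $\eta_0,v_0,\vt_0$ have no jump on $\Gamma$, and in case (I) that
$\dv u_0=0$ in $\Omega_-(0)$. The size of the data is
\[
\CI=\|\nabla\eta_0\|_{\CH^1}+\|\eta_0\|_{H^4(\Gamma)}
+\|(s_0,\beta q_0,v_0,\vt_0)\|_{\CH^1}+\|(\beta q_0,\vt_0)\|_{\CL^1}+[v_0].
\]
Here $[v_0]=\|v_0\|_{\CL^1}$ in case (C), and
$[v_0]=\inf_\phi(\|v_0-\nabla\phi\|_{\CL^1}+\|\nabla\phi\|_{\CH^0})$ in case (I),
with $\phi$ defined on $E$. Let $\wt=(1+t^2)^{1/2}$.

\begin{thm}\label{thm:main}
Assume \eqref{blake} and let $1/2<b<3/4$. There are $\epsilon,C>0$ with the
following property. If $\CI\le\epsilon^2$, then \eqref{eq:1.1} has a global
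strong solution, unique in the class of Theorem \ref{thm:lag} below. Moreover:

{\rm(i)} For all $t\ge0$,
\[
\|(u,\theta-\theta_\infty)\|_{L_2\cap L_\infty(\R^3)}
+\beta\|p-p_\infty\|_{L_2\cap L_\infty(\Omega_-(t))}
+\osc_{\Omega_+(t)}\rho+\osc_{\Gamma_t}H_t\le C\epsilon\wt^{-b}.
\]

{\rm(ii)} The Lagrange map $X(t)$, with $X(0)=X_0$, has a limit $X_\infty$, and
\[
\|X(t)-X_\infty\|_{W^1_\infty(\R^3)}+\|X(t)-X_\infty\|_{C^2(\Gamma)}
\le C\epsilon\wt^{1/2-b}.
\]
The surface $X_\infty(\Gamma)$ is a sphere with centre at distance at most
$C\epsilon$ from the origin. If $m_g$ is the mass of the gas, its radius
$R_\infty$ is the unique root near $1$ of
\begin{equation}\label{radius}
p_\infty+\frac{2\sigma}{R_\infty}=\frac{3m_g\CR\theta_\infty}{4\pi R_\infty^3},
\end{equation}
and the gas density tends uniformly to $3m_g/(4\pi R_\infty^3)$.
\end{thm}

\begin{thm}\label{thm:sharp}
If $3p_*\le2\sigma$, the conclusion of Theorem \ref{thm:main} is false. There are
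smooth data with $m_g=4\pi\rho_+/3$ and $\CI$ arbitrarily small for which no
solution in the class of Theorem \ref{thm:lag} satisfies {\rm(i)} and {\rm(ii)}
with $R_\infty=1$.
\end{thm}

\begin{remark}
(1) No relation among the viscosities, densities and conductivities is needed,
and the stress and the heat flux need not satisfy any compatibility condition at
$t=0$.\\
(2) All small, compactly supported perturbations which are smooth in
$\overline B$ and $\overline E$ and satisfy the standing assumptions are
admissible. In case (I) the norm $[v_0]$ also admits potential flows such as
$y/|y|^3$. These are not integrable, and they occur whenever the volume of the
bubble is changing.\\
(3) The exponent $b$ can be arbitrarily close to $3/4$, the $L_2$ decay rate of
the heat kernel. We do not claim that the other rates are optimal.
\end{remark}

We mention some related work. The linear theory of shape oscillations goes back
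to Plesset \cite{Ples}. For a compressible liquid, Shapiro and Weinstein
\cite{SW} proved decay for the linearized inviscid problem, and Zhao and Zou
\cite{ZZ} treated the nonlinear viscous problem under spherical symmetry.
Local solvability for a compressible and an incompressible fluid separated by a
closed interface is due to Denisova \cite{Den}. Global results for this pair of
fluids were obtained in bounded containers; see Solonnikov \cite{Sol}, and
Kubo and Shibata \cite{KS} for zero surface tension. For two incompressible fluids
in a container see K\"ohne, Pr\"uss and Wilke \cite{KPW}. In a container the
linearized problem decays exponentially up to finitely many modes, which is not
so in an unbounded liquid. One-phase free boundary problems in exterior domains
were solved globally by Shibata \cite{S17} and by Shibata and Zhang \cite{SZ},
both without surface tension. Giga and Gu \cite{GG} recently studied the collapse
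of a bubble with surface tension.

The paper proceeds as follows. Sect.~\ref{sec:2} contains the Lagrangian
formulation and the corresponding theorem. In Sect.~\ref{sec:3} we prove a
resolvent estimate and maximal regularity for time shifted equations.
The nonlinear terms are estimated in Sect.~\ref{sec:4}. In Sect.~\ref{sec:5} we
prove decay for the linearized equations and construct the solution. Theorems
\ref{thm:main} and \ref{thm:sharp} are proved in Sect.~\ref{sec:6}, and
Sect.~\ref{sec:7} comments on the scope of the method.

Our plan is taken from Shibata \cite{S21}. Lagrange coordinates remove the
transport terms, and the Lagrange map stays close to the identity if
$\wt^b\nabla v$ is square integrable in time for some $b>1/2$. To get this bound
for $\pd_tU-AU=F$, one solves $\pd_tU_1+U_1-AU_1=F$ with all boundary data, and
then $\pd_tU_2-AU_2=U_1$ with homogeneous boundary conditions. The first part
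decays like $F$, and the second is controlled by the decay of the semigroup.

Two obstacles appear for a bubble. First, the Lagrange map does not converge to
the identity, so that the nonlinear part of the surface tension, written in terms
of the displacement, does not visibly decay. It also loses a derivative. We
therefore use the mean curvature as an unknown, as is done for inviscid fluids in
\cite{ShZ}. Its evolution equation is linear in the velocity, and the modes of
degree one, which would exert a net force, are eliminated by the identity
$\int_{\Gamma_t}H_tn_t=0$. Second, \cite{S21} relies on known $L_p$-$L_q$ decay
estimates, and we know of none for the present system. We replace them by a
resolvent estimate which is uniform up to the imaginary axis modulo the viscous
and thermal dissipation. Its proof treats tangential derivatives before normal
ones as in Matsumura and Nishida \cite{MN}, and uses the effective viscous flux
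\cite{Hoff}.

Throughout, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of
$L_2$ on the set where the functions are defined, and $|\cdot|_r$ is the norm of
$H^r(\Gamma)$. Spaces such as $L_2(Y)$ and $H^r(Y)$, for a function space $Y$,
refer to the time interval $(0,\infty)$. We write $n=y$ on $\Gamma$, and $s_B$,
$h_\Gamma$ for mean values over $B$, $\Gamma$. The operator $Q$ removes the
spherical harmonics of degree one. We fix a radial $\chi\in C_0^\infty(\R^3)$
equal to $1$ for $|y|\le2$. Finally $A\lesssim A'$ means $A\le CA'$, where $C$
depends only on $b$ and the constitutive data. We often use the Sobolev
inequality $\|f\|_{L_6}\lesssim\|\nabla f\|$ on $\R^3$ and on $E$; in particular
$\|\nabla f\|$ controls $f$ on bounded sets when $f\in L_6$.

\section{Lagrangian formulation and statement of the result}\label{sec:2}

Let
\[
X=y+\eta,\qquad\eta=\eta_0+\int_0^tv\,d\tau,\qquad
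\mathbf C=\operatorname{cof}\nabla X,\qquad n_X=\mathbf Cn/|\mathbf Cn| .
\]
A subscript $X$ on a differential operator means that $\nabla$ is replaced by
$\nabla_X=(\nabla X)^{-\top}\nabla$. The unknowns $v,\vt,s,q$ are defined by
\[
u\circ X=v,\quad\theta\circ X=\theta_\infty(1+\vt),\quad
\rho\circ X=\rho_+(1+s)\text{ in }B,\quad p\circ X=p_\infty+q\text{ in }E .
\]
We put $\bar\rho=\rho_+$ in $B$, $\bar\rho=\rho_-$ in $E$, and
\[
\hat\rho=\rho\circ X,\quad a=\bar\rho c\theta_\infty,\quad k=\kappa\theta_\infty,
\quad\fp=p_*(s+\vt)\text{ in }B,\quad\fp=q\text{ in }E .
\]
Note that $\hat\rho$ is a smooth function of $(s,\beta q)$ in each phase.

Let $H[X]$ be the mean curvature of $X(\Gamma)$, regarded as a function on
$\Gamma$. It is linear in the second tangential derivatives of $X$, with
coefficients smooth in the first ones. Since $H^r(\Gamma)$ is an algebra for
$r>1$, the map $X\mapsto H[X]$ is smooth from a neighbourhood of the identity in
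$H^r(\Gamma)$ to $H^{r-2}(\Gamma)$ for $r=7/2$ and $r=4$. Its derivative at the
identity is $H'[\mathrm{id}]v=-(\Delta_\Gamma+2)(v\cdot n)$. We define the last
unknown $h=Qh$ by
\begin{equation}\label{def:h}
-(\Delta_\Gamma+2)h=Q(H[X]-2),
\end{equation}
and $h_0$ by the same formula with $X_0$. Then $|h_0|_4\lesssim\CI$.

On a closed surface both $\int n_t$ and $\int H_tn_t$ vanish. Hence
$\int_\Gamma\mathbf Cn=0$ and $\int_\Gamma H[X]\mathbf Cn=0$. Writing the part of
$H[X]$ of degree one as $K=\xi\cdot y$ and solving for $\xi\in\R^3$, we find
$H[X]=2-(\Delta_\Gamma+2)h+K$ with
\begin{equation}\label{def:K}
K=y\cdot\Bigl(\int_\Gamma\mathbf Cn\otimes y\Bigr)^{-1}
\int_\Gamma(\mathbf Cn-n)(\Delta_\Gamma+2)(h-h_\Gamma).
\end{equation}

We differentiate \eqref{def:h} in time. We also multiply the stress condition by
the matrix $\mathbf M=I+(n-n_X)\otimes n_X$, which is invertible for small
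$\nabla\eta$ and maps $n_X$ to $n$. Then $U=(s,q,v,\vt,h)$ satisfies the
following system with $\delta=0$:
\begin{equation}\label{lin}\begin{aligned}
(\pd_t+\delta)s+\dv v&=f_1&&\text{in }B,\\
\beta(\pd_t+\delta)q+\dv v&=f_2&&\text{in }E,\\
\bar\rho(\pd_t+\delta)v-\DV(S(v)-\fp I)&=f_3&&\text{in }\Omega,\\
a(\pd_t+\delta)\vt+p_*1_B\dv v-k\Delta\vt&=f_4&&\text{in }\Omega,\\
(\pd_t+\delta)h-Q(v\cdot n)&=f_5&&\text{on }\Gamma,\\
\jp{S(v)-\fp I}n+\sigma(\Delta_\Gamma+2)h\,n=g_1,\qquad
\jp{k\pd_n\vt}&=g_2&&\text{on }\Gamma .
\end{aligned}\end{equation}
It is always understood that $\jp v=0$, $\jp\vt=0$, $h=Qh$, $f_5=Qf_5$ and
$q\in L_6(E)$. In case (I) no initial value is prescribed for $q$, and $f_2$ is
given in the form $f_2=\dv\br$. The right members are
\begin{equation}\label{nonlin}\begin{aligned}
f_1&=\dv v-(1+s)\dv_Xv,\\
f_2&=\dv v-\beta\hat\rho P'(\hat\rho)\dv_Xv\ \text{ in case (C)},\qquad
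\br=(I-\mathbf C^\top)v\ \text{ in case (I)},\\
f_3&=(\bar\rho-\hat\rho)\pd_tv+\DV_XS_X(v)-\DV S(v)-(\nabla_X-\nabla)\fp
-p_*1_B\nabla_X(s\vt),\\
f_4&=(1-\hat\rho/\bar\rho)a\pd_t\vt+k(\Delta_X-\Delta)\vt+S_X(v):\nabla_Xv\\
&\qquad+p_*1_B\bigl(\dv v-(1+s)(1+\vt)\dv_Xv\bigr),\\
f_5&=-(\Delta_\Gamma+2)^{-1}Q\bigl(H'[X]-H'[\mathrm{id}]\bigr)v,\\
g_1&=\jp{S(v)}n-\mathbf M\jp{S_X(v)}n_X+(\sigma K-p_*s\vt)n,\\
g_2&=\jp{k\pd_n\vt}-\jp{k\nabla_X\vt}\cdot n_X .
\end{aligned}\end{equation}
In case (I) we used the Piola identity
$(\det\nabla X)\dv_Xv=\dv(\mathbf C^\top v)$, which also gives
$f_2=(I-\mathbf C):\nabla v$. We write $g=(g_1,g_2)$, denote the whole collection
of right members by $F$, and denote \eqref{nonlin} by $F(U)$.

At a fixed time we use the seminorms
\begin{align*}
D(U)&=\|\nabla(v,\vt)\|_{H^1(\Omega)}+\|\nabla s\|+\|\nabla q\|
+|h-h_\Gamma|_{5/2}+|p_*s_B+2\sigma h_\Gamma|,\\
N(U)&=\|(v,\vt)\|+\|s\|_{H^1(B)}+\beta\|q\|_{H^1(E)}+|h|_{3/2}.
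\end{align*}
A star on a norm means that $L_2$ and $H^1$ in space are replaced by $\CH^0$ and
$\CH^1$, and that each Sobolev index on $\Gamma$ is raised by $2$. We set
\[
\mathsf E(U)=\bigl\|\wt^b(D_*(U)+N_*(\pd_tU))\bigr\|_{L_2(0,\infty)}
+\sup_{t\ge0}\bigl(\wt^b\|(v,\vt,\beta q)\|_{\CH^1}+\|s\|_{\CH^1}+|h|_4\bigr).
\]

\begin{thm}\label{thm:lag}
Assume \eqref{blake} and let $1/2<b<3/4$. For all sufficiently small
$\epsilon>0$ and all data with $\CI\le\epsilon^2$, problem \eqref{lin},
\eqref{nonlin} with $\delta=0$ and initial value $U_0=(s_0,q_0,v_0,\vt_0,h_0)$
has exactly one solution with $\mathsf E(U)\le\epsilon$.
\end{thm}

\section{The resolvent problem and time shifted equations}\label{sec:3}

From here to the end of Sect.~\ref{sec:5} we assume \eqref{blake}. Put
\begin{gather*}
\CC(s,h)=\int_Bs+\int_\Gamma h,\qquad
\CB(h,h')=(\nabla_\Gamma h,\nabla_\Gamma h')-2(h,h'),\\
\CE(U)=(\bar\rho v,v)+(a\vt,\vt)+p_*\|s\|^2+\beta\|q\|^2+\sigma\CB(h,h).
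\end{gather*}
If $\CC(s,h)=0$, then $s_B=-3h_\Gamma$. The mean values then contribute
$4\pi(3p_*-2\sigma)|h_\Gamma|^2$ to $\CE$, and
$p_*s_B+2\sigma h_\Gamma=(2\sigma-3p_*)h_\Gamma$. The form $\CB$ vanishes on the
harmonics of degree one and is coercive on $H^1(\Gamma)$ in degrees at least two.
Therefore, when $\CC(s,h)=0$,
\begin{equation}\label{coer}
\CE(U)\simeq\|(v,\vt)\|^2+\|s\|^2+\beta\|q\|^2+|h|_1^2,\qquad
\|s\|_{H^1(B)}+|h|_{5/2}\lesssim D(U).
\end{equation}
We also have Korn's inequality $(S(v),\nabla v)\gtrsim\|\nabla v\|^2$ for
$v\in H^1(\R^3)$. Indeed, the trace-free part of $\frac12(\nabla v+\nabla v^\top)$
has squared norm $\frac12\|\nabla v\|^2+\frac16\|\dv v\|^2$.

The resolvent problem is \eqref{lin} with $\pd_t+\delta$ replaced by
$\lambda\in\mathbb C$. For it we use the norms $\|U\|_\lambda=D(U)+|\lambda|N(U)$
and
\[
\|F\|_\lambda=\|(f_1,f_2)\|_{H^1}+\|(f_3,f_4)\|+|f_5|_{3/2}
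+|g|_{1/2}+|\lambda|^{1/4}|g|_0+(1+|\lambda|)\|\br\| .
\]
Terms containing $\br$ are always omitted in case (C).

\begin{prop}\label{prop:res}
Let $\operatorname{Re}\lambda>0$, $\|F\|_\lambda<\infty$ and $\CC(f_1,f_5)=0$.
The resolvent problem has a unique solution with $\|U\|_\lambda<\infty$. It
satisfies $\CC(s,h)=0$ and, uniformly in $\lambda$,
\begin{equation}\label{res}
\|U\|_\lambda\lesssim\|F\|_\lambda+\|\nabla(v,\vt)\|,\qquad
\|U\|_\lambda\lesssim(1+|\lambda|^{-1})\|F\|_\lambda .
\end{equation}
\end{prop}

\begin{proof}
The first and fifth equations give $\lambda\CC(s,h)=\CC(f_1,f_5)=0$.

\emph{Step 1: reductions.} In case (I), solve $\Delta\phi=\dv\br$ in $E$ with
$\phi|_\Gamma=0$ and $\nabla\phi\in L_2$. Extend $\nabla\phi$ to a field $w$ on
$\R^3$ by an operator bounded in $L_2$ and $H^2$. Then
$|\lambda|\|w\|+\|w\|_{H^2}\lesssim\|F\|_\lambda$, and by interpolation also
$|\lambda|^{1/4}|\nabla w|_0\lesssim\|F\|_\lambda$. Subtracting $w$ from $v$ keeps
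the size of the data and the condition $\CC(f_1,f_5)=0$. So we may assume $\br=0$
and $f_2=0$ in case (I).

The system commutes with rotations, and our norms are equivalent to invariant
Hilbert norms. It is thus enough to treat one isotypic component of the action of
$SO(3)$, with constants independent of the component. On such a component $Z$ and
$\Delta_\Gamma$ are bounded operators.

\emph{Step 2: existence.} The momentum equation and the stress condition have the
weak form
\begin{equation}\label{weak}
\lambda(\bar\rho v,\varphi)+(S(v),\nabla\varphi)-(\fp,\dv\varphi)
+\sigma\CB(h,\varphi\cdot n)=(f_3,\varphi)-(g_1,\varphi)_\Gamma .
\end{equation}
Eliminate $s$ and $h$, and in case (C) also $q$, by their equations, and add the
weak form of the equation for $\vt$. We obtain a sesquilinear form for
$(v,\vt)\in H^1(\R^3)$. In case (I) we restrict $v$ and $\varphi$ by
$\dv v=\dv\varphi=0$ in $E$. On the diagonal the coupling of $v$ and $\vt$ is
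purely imaginary. The eliminated unknowns contribute $\lambda^{-1}$ times a
quantity which is nonnegative by \eqref{coer}, because
$\int_B\dv v=\int_\Gamma v\cdot n$. Hence the Lax--Milgram theorem gives a unique
weak solution.

In case (I), de Rham's theorem provides $q$. Since $Zv\in H^1$, the argument of
Step 5 shows that $\nabla^2(v,\vt)$, $\nabla s$ and $\nabla q$ belong to $L_2$;
away from $\Gamma$ it is applied after mollification. In case (I) we then
normalize $q\in L_6(E)$. The test fields may have nonzero flux through $\Gamma$,
so the stress condition holds without an additional constant. Thus
$\|U\|_\lambda<\infty$, and it remains to prove \eqref{res}. We abbreviate
\[
\ell=\|\nabla(v,\vt)\|,\qquad\mathsf F=\|F\|_\lambda,\qquad
\mathsf U=\|U\|_\lambda+\mathsf F .
\]

\emph{Step 3: energy identity.} Take $\varphi=v$ in \eqref{weak}, test the heat
equation with $\vt$, and use the other three equations. This gives
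\begin{equation}\label{enid}\begin{aligned}
&\lambda\{(\bar\rho v,v)+(a\vt,\vt)\}
+\bar\lambda\{p_*\|s\|^2+\beta\|q\|^2+\sigma\CB(h,h)\}\\
&\qquad+(S(v),\nabla v)+(k\nabla\vt,\nabla\vt)
+2ip_*\operatorname{Im}(\dv v,\vt)_B=J,
\end{aligned}\end{equation}
where
\[
J=(f_3,v)+(f_4,\vt)-(g,(v,\vt))_\Gamma+p_*(s,f_1)+(q,f_2)+\sigma\CB(h,f_5).
\]
The trace inequality $|v|_0\lesssim\|v\|^{3/4}\|v\|_{H^2(B)}^{1/4}$, and the same
for $\vt$, show that $|\lambda||J|\lesssim\mathsf F\mathsf U$. The real part of
\eqref{enid} therefore yields
\begin{equation}\label{res1}
|\lambda|\ell^2\lesssim\mathsf F\mathsf U .
\end{equation}
The equations for $s,q,h$ give
\begin{equation}\label{res2}
|\lambda|(\|s\|+\beta\|q\|+|h|_{1/2})\lesssim\mathsf F+\ell .
\end{equation}
Now multiply \eqref{enid} by $|\lambda|$ and solve for the first brace. Using
\eqref{res1}, \eqref{res2} and $|\CB(h,h)|\lesssim|h|_{3/2}|h|_{1/2}$, we get
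\begin{equation}\label{res3}
|\lambda|^2\|(v,\vt)\|^2\lesssim(\mathsf F+\ell)\mathsf U .
\end{equation}

\emph{Step 4: tangential derivatives.} Let $Z$ be one of the generators and take
$\varphi=-Z(\chi^2Zv)$ in \eqref{weak}. Every term containing $\nabla\chi$ has a
factor $Zv$ on a bounded set, and is $O(\ell\mathsf U)$. Up to such terms the
viscous term is $(S(\chi Zv),\nabla(\chi Zv))$, and the pressure and surface
terms are
\begin{align*}
&-(Z\fp,\chi^2Z\dv v)+\sigma\CB(Zh,Z(v\cdot n))\\
&\quad=\bar\lambda\{p_*\|Zs\|^2+\beta\|\chi Zq\|^2+\sigma\CB(Zh,Zh)\}\\
&\qquad-p_*(Zs,Zf_1)-(Zq,\chi^2Zf_2)-\sigma\CB(Zh,Zf_5)-p_*(Z\vt,Z\dv v)_B .
\end{align*}
The brace is nonnegative because $Zh$ has mean zero. The last line is
$O((\mathsf F+\ell)\mathsf U)$. Also $\|\varphi\|+|\varphi|_{-1/2}\lesssim\mathsf U$.
Taking the real part and using Korn's inequality, we obtain
\begin{equation}\label{res4}
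\|\nabla(\chi Zv)\|^2\lesssim(\mathsf F+\ell+|\lambda|\|v\|)\mathsf U .
\end{equation}

\emph{Step 5: the remaining derivatives.} Let
$\mathsf K=\mathsf F+\ell+|\lambda|\|(v,\vt)\|+\sum_Z\|\nabla(\chi Zv)\|$. We
claim that $\|U\|_\lambda\lesssim\mathsf K$. Set $\nu=\zeta+\frac43\mu$,
$\omega=\curl v$, and
\[
G=\nu\dv v-p_*s\ \text{ in }B,\qquad G=\nu\dv v-q\ \text{ in }E .
\]
In each phase the momentum equation reads
\begin{equation}\label{flux}
\nabla G=\mu\curl\omega+e,\qquad\|e\|\lesssim\mathsf K .
\end{equation}
Let $\psi$ be a smooth function vanishing near $\Gamma$ and equal to $1$ for
$|y|\le1/2$ and $|y|\ge2$. Since
$(\psi^2\nabla G,\curl\omega)=(\nabla\psi^2\times\nabla G,\omega)$, we get
$\|\psi\nabla G\|\lesssim\mathsf K$.

Next consider the shells $1/2<|y|<1$ and $1<|y|<2$. There
$y\cdot\curl\omega=(y\times\nabla)\cdot\omega$ is $O(\mathsf K)$ in $L_2$, and
hence so is $y\cdot\nabla G$. Applying $Z$ to \eqref{flux} shows that
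$\nabla ZG$ is $O(\mathsf K)$ in $H^{-1}$ of each shell. As $ZG$ has mean zero,
Ne\v cas' inequality $\|f-\text{mean}\|\lesssim\|\nabla f\|_{H^{-1}}$ bounds $ZG$
in $L_2$ there. Altogether $\|\nabla G\|\lesssim\mathsf K$.

The first two equations can be written as
\[
(\nu\lambda+p_*)s=\nu f_1-G,\qquad(\nu\beta\lambda+1)q=\nu f_2-G .
\]
Since $\operatorname{Re}\lambda>0$, they give
$(1+|\lambda|)\|\nabla s\|+(1+\beta|\lambda|)\|\nabla q\|\lesssim\mathsf K$, and
then $\|\nabla\dv v\|\lesssim\mathsf K$. By the momentum equation
$\|\Delta v\|\lesssim\mathsf K$ in each phase. Moreover
$|v|_{3/2}\lesssim\mathsf K$, by the trace theorem for $v$ and $\chi Zv$. The
regularity estimate for the Dirichlet problem in $B$ and $E$ gives
$\|\nabla^2v\|\lesssim\mathsf K$. The one for the scalar transmission problem
gives $\|\nabla^2\vt\|\lesssim\mathsf K$. The fifth equation gives
$|\lambda||h|_{3/2}\lesssim\mathsf K$. Finally, the normal component of the stress
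condition shows that
\[
|p_*s_B+\sigma(\Delta_\Gamma+2)h|_{1/2}\lesssim\mathsf K,
\]
which bounds the last two terms of $D(U)$. With \eqref{res2} the claim follows.

Insert \eqref{res3} and \eqref{res4} into the claim. Young's inequality gives the
first estimate in \eqref{res}, and \eqref{res1} then gives the second.
\end{proof}

For time dependent data we write
\begin{align*}
\|F\|_{\mathbb F}={}&\|(f_1,f_2)\|_{L_2(H^1)}+\|(f_3,f_4)\|_{L_2(L_2)}
+\|f_5\|_{L_2(H^{3/2}(\Gamma))}\\
&+\|g\|_{L_2(H^{1/2}(\Gamma))}+\|g\|_{H^{1/4}(L_2(\Gamma))}+\|\br\|_{H^1(L_2)},
\end{align*}
and $\|U_0\|_{\mathbb I}=\|(s_0,\beta q_0,v_0,\vt_0)\|_{H^1}+|h_0|_2$. In case (I)
we require $\dv v_0=\dv\br(0)$ in $E$. Uniqueness always refers to the class of
$U$ with $e^{-\gamma t}(D(U)+N(U)+N(\pd_tU))\in L_2(0,\infty)$ for all $\gamma>0$.

\begin{thm}\label{thm:shift}
Let $\CC(f_1,f_5)=0$ for all $t$, and $\CC(s_0,h_0)=0$.

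{\rm(a)} Let $\delta=0$, $U_0=0$, $\br(0)=0$, and
$\|e^{-\gamma t}F\|_{\mathbb F}<\infty$ for all $\gamma>0$. Then \eqref{lin} has
a unique solution, and uniformly in $0<\gamma\le1$,
\begin{equation}\label{apri}
\|e^{-\gamma t}(D(U)+N(\pd_tU))\|_{L_2}\lesssim\|e^{-\gamma t}F\|_{\mathbb F}
+\|e^{-\gamma t}\nabla(v,\vt)\|_{L_2(L_2)} .
\end{equation}

{\rm(b)} Let $\delta=1$. If the right side below is finite, then \eqref{lin} has a
unique solution with initial value $U_0$, and
\begin{equation}\label{shift}
\|\wt^b(D(U)+N(U)+N(\pd_tU))\|_{L_2}\lesssim\|U_0\|_{\mathbb I}
+\|\wt^bF\|_{\mathbb F}.
\end{equation}
\end{thm}

\begin{proof}
Extend the data by zero to $t<0$. This is bounded on $H^{1/4}$, and on $H^1$ for
functions vanishing at $t=0$. The solution operator of Proposition
\ref{prop:res} is holomorphic in $\operatorname{Re}\lambda>0$. So the Laplace
transform, the Paley--Wiener theorem and the second estimate in \eqref{res} give
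existence and uniqueness in (a). Plancherel's theorem on the line
$\operatorname{Re}\lambda=\gamma$ and the first estimate in \eqref{res} give
\eqref{apri}.

For (b) we first subtract from $U$ the function
\[
U^0=e^{-t}\bigl(s_0,\ q_0,\ e^{t\Delta}v_0,\ e^{t\Delta}\vt_0,\
e^{-t\sqrt{-\Delta_\Gamma}}h_0\bigr),
\]
where $e^{t\Delta}$ is the heat semigroup on $\R^3$, and $q_0=0$ in case (I). It
satisfies $\CC=0$ and the bound \eqref{shift}. By the parabolic trace theorem it
changes $\wt^bF$ by $O(\|U_0\|_{\mathbb I})$ in $\mathbb F$. In case (I) the new
field $\br(0)$ is solenoidal, and we replace $\br$ by $\br-e^{-t}\br(0)$. Thus we
may assume $U_0=0$ and $\br(0)=0$.

The resolvent parameter is now $\lambda+1$, whose modulus is at least $1$ when
$\operatorname{Re}\lambda\ge0$. The second estimate in \eqref{res} gives a
solution and \eqref{shift} without the weight. As in \cite{S21}, $\wt^bU$ solves
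the same equations with data
$\wt^bF+bt\wt^{b-2}(s,\beta q,\bar\rho v,a\vt,h,0)$. Since $b\le1$, the added
term is bounded in $\mathbb F$ by $\|N(U)\|_{L_2}$. Uniqueness and the unweighted
estimate now give \eqref{shift}.
\end{proof}

\section{Estimates of the nonlinear terms}\label{sec:4}

\begin{lem}\label{lem:prod}
We have $\|f\|_{L_\infty}+|f|_{5/2}\lesssim\|f\|_{\CH^1}$, with the trace taken
from either side, and
\[
\|ff'\|_{\CH^j}\lesssim\|f\|_{\CH^1}\|f'\|_{\CH^j}\quad(j=0,1),\qquad
\|ff'\|_{\CL^1}\lesssim\|f\|_{\CH^0}\|f'\|_{\CH^0}.
\]
If $\Phi$ is smooth, $\Phi(0)=0$ and $\|f\|_{\CH^1}$ is small, then
$\|\Phi(f)\|_{\CH^1}\lesssim\|f\|_{\CH^1}$.
\end{lem}

\begin{proof}
For $|y|\ge1/4$, regard functions as depending on the radius with values in the
algebra $H^2(\Gamma)$. Then $f'$ and $\chi_0\nabla f'$ are square integrable in
the radius if $f'\in\CH^0$. By the one-dimensional Sobolev inequality, $f$ and
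$\chi_0\nabla f$ are bounded in the radius if $f\in\CH^1$. This gives the
$L_\infty$ bound and the case $j=0$ in that region. For $|y|\le1/2$ we have
$Z^\alpha f\in H^2$ and $Z^\alpha f'\in H^1$, and we use $H^2\subset L_\infty$ and
$H^2\cdot H^1\subset H^1$. The case $j=1$ follows by Leibniz' rule, and the bound
for $\Phi(f)$ follows in the same two regions by the chain rule. The remaining
bounds are the trace theorem for $Z^\alpha f$ and the Schwarz inequality.
\end{proof}

Define
\[
\|F\|_{\mathbb Y}=\|\wt^bF\|_{\mathbb F_*}
+\|\wt^b(\beta f_2,f_3,f_4)\|_{L_2(\CL^1)},
\]
and let $\mathcal U_\epsilon$ be the set of $U$ with initial value $U_0$ and
$\mathsf E(U)\le\epsilon$.

\begin{prop}\label{prop:non}
If $\epsilon$ is small, $\CI\le\epsilon^2$ and $U,U'\in\mathcal U_\epsilon$, then
\[
\|F(U)\|_{\mathbb Y}\lesssim\epsilon^2,\qquad
\|F(U)-F(U')\|_{\mathbb Y}\lesssim\epsilon\,\mathsf E(U-U').
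\]
\end{prop}

\begin{proof}
We have $\|v\|_{L_\infty}+|v|_{7/2}\lesssim\|\nabla v\|_{\CH^1}$. Since $2b>1$,
\begin{equation}\label{L1}
\int_t^\infty\bigl(\|\nabla v\|_{\CH^1}+\|v\|_{L_\infty}+|v|_{7/2}\bigr)d\tau
\lesssim\wt^{1/2-b}\,\mathsf E(U).
\end{equation}
Hence $w=(\nabla\eta,s,\beta q,\vt)$ satisfies
\begin{equation}\label{w}
\sup_t(\|w\|_{\CH^1}+|\eta|_{7/2})+\|\pd_t(\nabla\eta,s)\|_{L_2(\CH^1)}
\lesssim\epsilon .
\end{equation}
Below, $\Phi$ and $\Psi$ denote functions smooth in each phase, with $\Phi(0)=0$.

\emph{Interior terms.} The terms $f_1,f_2$ have the form $\Phi(w)\nabla v$. The
terms $f_3,f_4$ are sums of
\[
\Phi(w)\,\bigl(\pd_t(v,\vt),\nabla^2(v,\vt),\nabla(v,\vt),\nabla s,\nabla q\bigr),
\qquad\Psi(w)\nabla^2\eta\,\nabla(v,\vt),\qquad\Psi(w)\nabla v\,\nabla v .
\]
By Lemma \ref{lem:prod} and \eqref{w}, each is bounded by
$C\epsilon(D_*(U)+N_*(\pd_tU))$ in the required spatial norms, including $\CL^1$.
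For the last two products we put $\nabla^2\eta$, respectively one factor
$\nabla v$, in $L_\infty(\CH^0)$.

In case (I), $\br=\Phi(\nabla\eta)v$. We estimate $Z^\alpha\br$ in $L_2$ by placing
the first factor in $L_3$ and the second in $L_6$. We estimate
$\pd_t\br=\Phi(\nabla\eta)\pd_tv+\Psi(\nabla\eta)(\nabla v)v$ by Lemma
\ref{lem:prod}, with $v\in L_\infty(\CH^1)$. The same bound results.

\emph{The curvature equation.} The smoothness of $H$ gives
$|f_5|_{7/2}\lesssim|\eta|_{7/2}|v|_{7/2}\lesssim\epsilon D_*(U)$.

\emph{Interface terms.} Let $\mathbb G=L_2(H^{5/2}(\Gamma))\cap H^{1/4}(H^2(\Gamma))$.
Near $\Gamma$ the functions $\wt^bZ^\alpha(v,\vt)$ belong to
$L_2(H^2)\cap H^1(L_2)$ in each phase. By the parabolic trace theorem, the traces
of $\wt^b\nabla(v,\vt)$ and $\wt^b\vt$ are $O(\mathsf E(U))$ in $\mathbb G$. So is
$\wt^b(\Delta_\Gamma+2)(h-h_\Gamma)$ after integration against any smooth
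function. In fact $\wt^b(h-h_\Gamma)$ is $O(\mathsf E(U))$ in
$H^1(H^{7/2}(\Gamma))$.

Consider the algebra of functions $d$ with norm
$\sup_t|d|_{5/2}+\|\pd_td\|_{L_2(H^{5/2}(\Gamma))}$. It acts by multiplication on
$L_2(H^r(\Gamma))$ and $H^1(H^r(\Gamma))$ for $0\le r\le5/2$, hence on $\mathbb G$
by interpolation. By \eqref{nonlin} and \eqref{def:K}, each term of $g$ is one of
the quantities above multiplied by a coefficient which is a smooth function of
$y$ and the traces of $(\nabla\eta,s)$, vanishing when these traces vanish. In $K$
this is followed by an integration and by a bounded matrix factor of the same
regularity. By \eqref{w} the small coefficients are $O(\epsilon)$ in the algebra.
Thus $\|\wt^bg\|_{\mathbb G}\lesssim\epsilon\,\mathsf E(U)$.

This proves the first estimate. For $U-U'$, the norms in \eqref{w} of $w-w'$ and
$\eta-\eta'$ are $O(\mathsf E(U-U'))$. We write the difference of each product as
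a sum in which one factor at a time is replaced by a difference, and apply the
mean value theorem to the coefficients. Each resulting term retains another
factor of size $O(\epsilon)$, so the same bounds give the second estimate.
\end{proof}

\section{Decay estimates for the linearized equations}\label{sec:5}

Let
\[
\CI'=\|U_0\|_{\mathbb I_*}+\|(\beta q_0,\vt_0)\|_{\CL^1}+[v_0],
\]
so that $\CI'\lesssim\CI$ for the data of Sect.~\ref{sec:2}.

\begin{thm}\label{thm:lin}
Let $\CI'+\|F\|_{\mathbb Y}<\infty$, and in case {\rm(I)} let
$\dv v_0=\dv\br(0)$ in $E$. Then \eqref{lin} with $\delta=0$ has a unique solution
with initial value $U_0$, and $\mathsf E(U)\lesssim\CI'+\|F\|_{\mathbb Y}$.
\end{thm}

\begin{proof}
\emph{Step 1: the neutral mode.} The constant state $\mathbf e$ with
$s=-2\sigma/p_*$, $h=1$ and the other components zero solves the homogeneous
equations. It satisfies $D_*(\mathbf e)=0$ and
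$\CC(\mathbf e)=4\pi(1-2\sigma/3p_*)>0$. Put
\[
m(t)=\CC(\mathbf e)^{-1}\Bigl(\CC(s_0,h_0)+\int_0^t\CC(f_1,f_5)\,d\tau\Bigr).
\]
Since $2b>1$, we have $\mathsf E(m\mathbf e)\lesssim\CI'+\|F\|_{\mathbb Y}$.
Subtracting $m\mathbf e$ from $U$, we may assume that $\CC$ vanishes on the data.
It then vanishes on all solutions below, and \eqref{coer} applies.

Let $M$ be the analogue of $\CI'+\|F\|_{\mathbb Y}$ without stars and without
rotation derivatives. Set $\mathsf X_r(U)=\|\wt^r(D(U)+N(\pd_tU))\|_{L_2}$. In
Steps 2--4 we prove
\begin{equation}\label{base}
\mathsf X_b(U)+\sup_t\wt^b\bigl(\|(s,\beta q,v,\vt)\|_{H^1}+|h|_2\bigr)\lesssim M .
\end{equation}
We write $U=U_1+U_2$. Here $U_1$ solves the time shifted equations, that is,
\eqref{lin} with $\delta=1$, data $F$ and initial value $U_0$. The function $U_2$
solves the compensating equations, that is, \eqref{lin} with $\delta=0$, zero
initial value, $g=0$, $\br=0$ and
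\[
(f_1,\dots,f_5)=(s_1,\beta q_1,\bar\rho v_1,a\vt_1,h_1).
\]
Both exist by Theorem \ref{thm:shift}, and the left side of \eqref{shift} for
$U_1$ is $O(M)$.

\emph{Step 2: the far field.} Let $\chi_\infty=1-\chi$, and let $\mathbb P$ be the
Leray projection on $\R^3$. Define
\[
W(U)=(\mathbb P(\chi_\infty v),\chi_\infty\vt)\ \text{ in case (I)},\qquad
W(U)=\chi_\infty(q,v,\vt)\ \text{ in case (C)},
\]
and $\tn W=\|\widehat W\|_{L_\infty}+\|W\|$, where the hat is the Fourier
transform. Let $A_0$ be the constant coefficient operator of the liquid on $\R^3$.
In case (I) it is a pair of Laplacians. In case (C) it consists of the linearized
barotropic Navier--Stokes system and a Laplacian. In both cases its symbol obeys
\[
|e^{tA_0(\xi)}|\lesssim\exp\bigl(-c_0t|\xi|^2/(1+|\xi|^2)\bigr)\quad
\text{for some }c_0>0;
\]
for case (C) see \cite{UKS}. Consequently
\begin{equation}\label{free}
\tn{e^{tA_0}W}\lesssim\tn W,\qquad\|e^{tA_0}W\|\lesssim\wt^{-3/4}\tn W .
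\end{equation}

Multiply the equations in $E$ by $\chi_\infty$, and in case (I) apply $\mathbb P$,
which removes all gradients. The commutators have compact support and contain
only $q$, $v$, $\vt$, $\nabla v$, $\nabla\vt$. They are therefore bounded by
$D(U)$ in $L_1\cap L_2$. With $W_j=W(U_j)$ we obtain
\begin{align*}
\pd_tW_1+W_1-A_0W_1&=G_1,&\tn{G_1}&\lesssim D(U_1)
+\|(\beta f_2,f_3,f_4)\|_{L_1\cap L_2(E)},\\
\pd_tW_2-A_0W_2&=W_1+G_2,&\tn{G_2}&\lesssim D(U_2).
\end{align*}
We have $\tn{W_1(0)}\lesssim M$. In case (I) this uses
$\mathbb P(\chi_\infty\nabla\phi)=-\mathbb P(\phi\nabla\chi_\infty)$, with $\phi$
normalized in $L_6(E)$. Duhamel's formula, the factor $e^{-t}$ produced by the
shift, and Young's inequality now give
\begin{equation}\label{j}
\|\wt^bj\|_{L_2}\lesssim M,\qquad\text{where }j(t)=N(U_1)+\tn{W_1}.
\end{equation}

Next, $\CE(U_2)^{1/2}\lesssim\|W_2\|+D(U_2)$. In case (I) this follows from
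$\dv v_2=0$ in $E$, since then
\[
\|(I-\mathbb P)(\chi_\infty v_2)\|
=\|\nabla\Delta^{-1}(v_2\cdot\nabla\chi_\infty)\|
\lesssim\|v_2\cdot\nabla\chi_\infty\|_{L_{6/5}} .
\]
Hence by \eqref{free},
\begin{equation}\label{duh}
\CE(U_2)^{1/2}(t)\lesssim D(U_2)(t)
+\int_0^t\langle t-\tau\rangle^{-3/4}(j+D(U_2))(\tau)\,d\tau .
\end{equation}
Put $\mathsf Y_r=\|\wt^{r-1/2}\CE(U_2)^{1/2}\|_{L_2}$. We claim that
\begin{equation}\label{Y}
\mathsf Y_r\lesssim M+\mathsf X_{r'}(U_2)\qquad\text{if }0\le r'\le r\le b
\text{ and }r-r'<1/4 .
\end{equation}
Let $z=j+D(U_2)$, and multiply \eqref{duh} by $\wt^{r-1/2}$. The first term on the
right is harmless. The part $\tau<t/2$ of the integral is at most a constant times
\[
\wt^{r-5/4}\Bigl(\int_0^t\langle\tau\rangle^{-2r'}d\tau\Bigr)^{1/2}
\|\langle\tau\rangle^{r'}z\|_{L_2}.
\]
This is square integrable in $t$, because $r<3/4$ and $r-r'<1/4$. For $\tau>t/2$
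we have
\[
\wt^{r-1/2}\langle t-\tau\rangle^{-3/4}
\lesssim\langle t-\tau\rangle^{r-r'-5/4}\langle\tau\rangle^{r'},
\]
and the kernel on the right is integrable. This proves \eqref{Y}.

\emph{Step 3: the energy inequality.} The compensating equations have homogeneous
boundary and divergence conditions. The computation leading to \eqref{enid} gives
\[
\tfrac12\tfrac d{dt}\CE(U_2)+(S(v_2),\nabla v_2)+(k\nabla\vt_2,\nabla\vt_2)
=\CE(U_1,U_2),
\]
where the right side is the bilinear form associated with $\CE$. We split it by
$1=\chi+\chi_\infty$. The part on bounded sets is $O(N(U_1)D(U_2))$. For the far
part we use $\||\nabla|^{-1}W_1\|\lesssim\tn{W_1}$, which holds in three
dimensions. In case (I) there remains the gradient
$\nabla\phi=(I-\mathbb P)(\chi_\infty v_1)$ with $\phi\in L_6$, for which
\[
|(\nabla\phi,v_2)|=|(\phi,\dv v_2)_B|\lesssim\|v_1\|\|\nabla v_2\| .
\]
Thus, for some $c_1>0$,
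\begin{equation}\label{en2}
\tfrac d{dt}\CE(U_2)+c_1\|\nabla(v_2,\vt_2)\|^2\lesssim j\,D(U_2).
\end{equation}

\emph{Step 4: raising the weight.} Let $0\le r\le b$ and $0<\gamma\le1$. The
quantity
\[
\m athsf{X}=\|e^{-\gamma t}\wt^r(D(U_2)+N(\pd_tU_2))\|_{L_2}
\]
is finite by Theorem \ref{thm:shift}. Apply \eqref{apri} to $\wt^rU_2$. The
derivative of the weight produces data of size $r\wt^{r-1}N(U_2)$, and
$N(U_2)\lesssim D(U_2)+\CE(U_2)^{1/2}$. Therefore
\[
\mathsf X\lesssim M+\|e^{-\gamma t}\wt^r\nabla(v_2,\vt_2)\|_{L_2(L_2)}
+r(\mathsf X_0(U_2)+\mathsf Y_r).
\]
Multiplying \eqref{en2} by $e^{-2\gamma t}\wt^{2r}$ and using \eqref{j}, we get
\[
\sup_te^{-2\gamma t}\wt^{2r}\CE(U_2)
+\|e^{-\gamma t}\wt^r\nabla(v_2,\vt_2)\|_{L_2(L_2)}^2
\lesssim M\mathsf X+r\mathsf Y_r^2 .
\]
The terms with the factor $r$ are absent for $r=0$. We combine the two
inequalities, absorb $\mathsf X$, and let $\gamma\to0$:
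\[
\mathsf X_r(U_2)+\sup_t\wt^r\CE(U_2)^{1/2}
\lesssim M+r(\mathsf X_0(U_2)+\mathsf Y_r).
\]
Use this successively for $r=0,\ b/3,\ 2b/3,\ b$. Since $b/3<1/4$, estimate
\eqref{Y} bounds $\mathsf Y_r$ by the result of the preceding step. Hence
$\mathsf X_b(U_2)+\sup_t\wt^b\CE(U_2)^{1/2}\lesssim M$. The same holds for $U_1$
by \eqref{shift}. On unit time intervals we now use the embeddings
\[
L_2(H^2)\cap H^1(L_2)\subset C(H^1),\qquad
L_2(H^{5/2})\cap H^1(H^{3/2})\subset C(H^2),\qquad H^1(H^1)\subset C(H^1),
\]
and obtain \eqref{base}.

\emph{Step 5: the starred norms.} By rotation invariance, difference quotients and
uniqueness, $Z^\alpha U$ solves \eqref{lin} with data $Z^\alpha F$ and
$Z^\alpha U_0$. So \eqref{base} applies to it for $|\alpha|\le2$.

Let $(\tilde s,\tilde v,\tilde\vt)$ be the corresponding components of
$Z^\alpha U$. Then $(\chi_0\tilde s,0,\chi_0\tilde v,\chi_0\tilde\vt,0)$ solves
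\eqref{lin} with $g=0$ and data supported in $B$. These data are
$\chi_0Z^\alpha(f_1,0,f_3,f_4,0)$ plus commutators. The commutator in the first
equation is $\tilde v\cdot\nabla\chi_0$, whose $H^2$ norm is $O(D(Z^\alpha U))$.
The others contain only $\tilde s$ and derivatives of order at most one of
$(\tilde v,\tilde\vt)$, so their $H^1$ norms are $O(D(Z^\alpha U))$. Hence the
difference quotients of this solution in $y_i$ have data with
$M\lesssim\CI'+\|F\|_{\mathbb Y}$, and $\CC$ vanishes on them. Applying
\eqref{base} once more bounds the terms of $\mathsf E(U)$ that contain
$\chi_0\nabla$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
For $U\in\mathcal U_\epsilon$, let $\mathcal S(U)$ be the solution given by
Theorem \ref{thm:lin} with data $F(U)$ and $U_0$. In case (I) the compatibility
condition is $\dv(\mathbf C(0)^\top v_0)=0$, which is our assumption on $u_0$. By
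Theorem \ref{thm:lin} and Proposition \ref{prop:non},
\[
\mathsf E(\mathcal S(U))\le C\epsilon^2,\qquad
\mathsf E(\mathcal S(U)-\mathcal S(U'))\le C\epsilon\,\mathsf E(U-U').
\]
The set $\mathcal U_\epsilon$ is complete. It is not empty, since it contains the
solution of the linear problem whose only nonzero right member is
$\br=e^{-t}(I-\mathbf C(0)^\top)v_0$ in case (I), and $F=0$ in case (C). For
$C\epsilon<1$, the map $\mathcal S$ is a contraction of $\mathcal U_\epsilon$ into
itself, and its unique fixed point is the required solution.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:sharp}}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U$ be the solution of Theorem \ref{thm:lag}. By \eqref{w}, $\eta$ is
continuous across $\Gamma$ with a small Lipschitz constant. So $X(t)$ is a
bi-Lipschitz map of $\R^3$ onto itself, and the density and temperature stay
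positive.

The fifth equation of \eqref{lin}, with $f_5$ from \eqref{nonlin}, says that both
sides of \eqref{def:h} have the same time derivative. They agree at $t=0$, so
\eqref{def:h} holds for all $t$. Then $K$ is the part of $H[X]$ of degree one. As
$\mathbf M$ is invertible, the computations of Sect.~\ref{sec:2} can be reversed,
and we obtain a solution of \eqref{eq:1.1} with $\Omega_+(t)=X(t)(B)$. By Lemma
\ref{lem:prod}, all terms of the equations in $\Omega_\pm(t)$ are square
integrable locally in time. Conversely, a solution of \eqref{eq:1.1} in this class
solves \eqref{lin}, \eqref{nonlin}, which gives uniqueness.

The bounds for $u$, $\theta$ and $p$ in (i) are contained in
$\mathsf E(U)\le\epsilon$. The embeddings used in Step 4 above give
\begin{equation}\label{osc}
\|\nabla s\|_{\CH^0}+|h-h_\Gamma|_4+|p_*s_B+2\sigma h_\Gamma|
\lesssim\epsilon\wt^{-b}.
\end{equation}
With Poincar\'e's inequality, Lemma \ref{lem:prod} and \eqref{def:K}, this bounds
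the oscillations of $\rho$ and $H_t$.

The existence of $X_\infty$ and the rate in (ii) follow from \eqref{L1} and
$H^{7/2}(\Gamma)\subset C^2(\Gamma)$. Since $N_*(\pd_tU)$ is integrable in time,
$s$ and $h$ converge uniformly. By \eqref{osc} their limits are constants
$s_\infty$, $h_\infty$ with $p_*s_\infty+2\sigma h_\infty=0$. Thus
$H[X_\infty]=2-2h_\infty$ is constant. By Alexandrov's theorem the compact
embedded surface $X_\infty(\Gamma)$ is a sphere, of radius
$R_\infty=(1-h_\infty)^{-1}$. Its centre is $O(\epsilon)$ by \eqref{w}. Moreover
\[
p_\infty+2\sigma/R_\infty=p_*-2\sigma h_\infty=\CR\theta_\infty\rho_+(1+s_\infty).
\]
Conservation of mass gives $\rho_+(1+s_\infty)=3m_g/(4\pi R_\infty^3)$, and hence
\eqref{radius}. The root is locally unique: at the reference equilibrium, the
derivative in $R_\infty$ of the difference of the two sides of \eqref{radius} is
$3p_*-2\sigma\ne0$.
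\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use the available energy; see \cite{BV,LW1} for its counterpart in the isobaric
model. Let $e(\rho)=\int_{\rho_-}^\rho(P(r)-p_\infty)r^{-2}dr$ in case (C) and
$e=0$ in case (I), and put
\begin{align*}
\mathcal A(t)={}&\int_{\R^3}\rho\Bigl(\frac{|u|^2}2
+c\Bigl(\theta-\theta_\infty-\theta_\infty\log\frac\theta{\theta_\infty}\Bigr)\Bigr)
+\CR\theta_\infty\int_{\Omega_+(t)}\rho\log\rho\\
&+\int_{\Omega_-(t)}\rho e(\rho)+\sigma|\Gamma_t|+p_\infty|\Omega_+(t)| .
\end{align*}
Multiply the momentum equation by $u$ and the heat equation by
$1-\theta_\infty/\theta$, and use the continuity equation. For solutions in the
class of Theorem \ref{thm:lag} the integrations by parts are legitimate, and we
find
\[
\frac{d\mathcal A}{dt}=-\theta_\infty\int_{\R^3}
\Bigl(\frac{S(u):\nabla u}\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Bigr)\le0 .
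\]
Take as initial state a ball of radius $R$ with gas density $\rho_+R^{-3}$, and
with $u_0=0$, $\theta_0=\theta_\infty$ and liquid density $\rho_-$. Choosing
$\eta_0=(R-1)\chi y$ gives $\CI\lesssim|R-1|$. Up to a constant independent of
$R$,
\[
\mathcal A(0)=A(R)=4\pi\bigl(-p_*\log R+\sigma R^2+p_\infty R^3/3\bigr).
\]
We have $A'(1)=0$, $A''(1)=4\pi(3p_*-2\sigma)$ and $A'''(1)=-16\pi\sigma$. So if
$3p_*\le2\sigma$, then $A(R)<A(1)$ for all $R>1$ close to $1$. A solution
satisfying (i) and (ii) with $R_\infty=1$ would have $\mathcal A(t)\to A(1)$, which
contradicts the monotonicity of $\mathcal A$. Finally, for this mass the roots of
\eqref{radius} are the critical points of $A$, among which $1$ is isolated. So no
other limit radius near $1$ is possible.
\end{proof}

\section{Comments on the method}\label{sec:7}

The two restrictions on $b$ have different origins. The Lagrange map converges
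because $b>1/2$, and the far field estimate \eqref{Y} requires $b<3/4$. In
dimension $d$ the exponent $3/4$ in \eqref{free} becomes $d/4$, so there is no
admissible $b$ for $d=2$. The method of \cite{S21} also stops short of two
dimensions.

The symmetry of the equilibrium supplies the derivatives $Z$. They let us work
with Plancherel's theorem in place of $\mathcal R$-bounded solution operators, and
still obtain a Lipschitz velocity. Several bubbles, or a bubble near a wall, would
need a substitute for them. In case (C) our constants depend on $\beta$, and the
limit $\beta\to0$ is not addressed.

\begin{thebibliography}{99}
\bibitem{BV} Z.~Biro and J.~J.~L.~Vel\'azquez, Analysis of a free boundary problem
arising in bubble dynamics, SIAM J. Math. Anal. 32 (2000).
\bibitem{Blake} F.~G.~Blake, The onset of cavitation in liquids, Technical
Memorandum 12, Acoustics Research Laboratory, Harvard University, 1949.
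\bibitem{Den} I.~V.~Denisova, Evolution of compressible and incompressible fluids
separated by a closed interface, Interfaces Free Bound. 2 (2000).
\bibitem{GG} Y.~Giga and Z.~Gu, On existence of a collapsed bubble with surface
tension in viscous incompressible fluid, arXiv:2606.31266.
\bibitem{Hoff} D.~Hoff, Global solutions of the Navier--Stokes equations for
multidimensional compressible flow with discontinuous initial data,
J. Differential Equations 120 (1995).
\bibitem{KPW} M.~K\"ohne, J.~Pr\"uss and M.~Wilke, Qualitative behaviour of
solutions for the two-phase Navier--Stokes equations with surface tension,
Math. Ann. 356 (2013).
\bibitem{KS} T.~Kubo and Y.~Shibata, On the evolution of compressible and
incompressible viscous fluids with a sharp interface, Mathematics 9 (2021).
\bibitem{LW1} C.-C.~Lai and M.~I.~Weinstein, Free boundary problem for a gas
bubble in a liquid, and exponential stability of the manifold of spherically
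symmetric equilibria, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem{LW2} C.-C.~Lai and M.~I.~Weinstein, Asymmetric deformations of a
perturbed spherical bubble in an incompressible fluid, arXiv preprint, 2024.
\bibitem{MN} A.~Matsumura and T.~Nishida, Initial boundary value problems for the
equations of motion of compressible viscous and heat-conductive fluids,
Comm. Math. Phys. 89 (1983).
\bibitem{Ples} M.~S.~Plesset, On the stability of fluid flows with spherical
symmetry, J. Appl. Phys. 25 (1954).
\bibitem{Pros} A.~Prosperetti, The thermal behaviour of oscillating gas bubbles,
J. Fluid Mech. 222 (1991).
\bibitem{SW} A.~M.~Shapiro and M.~I.~Weinstein, Radiative decay of bubble
oscillations in a compressible fluid, SIAM J. Math. Anal. 43 (2011).
\bibitem{ShZ} J.~Shatah and C.~Zeng, Geometry and a priori estimates for free
boundary problems of the Euler equation, Comm. Pure Appl. Math. 61 (2008).
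\bibitem{S17} Y.~Shibata, Global wellposedness of a free boundary problem for the
Navier--Stokes equations in an exterior domain, Fluid Mech. Res. Int. 1 (2017),
56--72.
\bibitem{S21} Y.~Shibata, New thought on Matsumura--Nishida theory in the
$L_p$-$L_q$ maximal regularity framework, arXiv preprint, July 2021.
\bibitem{SZ} Y.~Shibata and X.~Zhang, Global wellposedness of the 3D compressible
Navier--Stokes equations with free surface in the maximal regularity class,
Nonlinearity 36 (2023).
\bibitem{Sol} V.~A.~Solonnikov, $L_2$-theory for two viscous fluids of different
types: compressible and incompressible, Algebra i Analiz 32 (2020).
\bibitem{UKS} T.~Umeda, S.~Kawashima and Y.~Shizuta, On the decay of solutions to
the linearized equations of electro-magneto-fluid dynamics, Japan J. Appl. Math.
1 (1984).
\bibitem{ZZ} L.~Zhao and L.~Zou, preprint on the spherically symmetric motion of a
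compressible viscous liquid outside a gas bubble, arXiv, 2022.
\end{thebibliography}
\end{document}
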